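\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\di}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Amin}{\mathcal A_{\min}}
\newcommand{\Amax}{\mathcal A_{\max}}
\newcommand{\eps}{\varepsilon}

\title{A $C^1$-local systolic inequality for Besse odd-symplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An odd-symplectic form is Besse if its characteristics are the orbits of a circle action, and Zoll if this action is free. Benedetti and Kang conjectured a systolic-diastolic inequality near Zoll forms, which is known in the $C^2$-topology by their work and that of Sanjay.

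We prove the inequality near every Besse form, in every dimension, in the $C^1$-topology and with a remainder term. Only the characteristic line field has to be $C^1$-close to the periodic one; the form itself is subject to a pointwise taming condition. The inequality fails in every H\"older topology below $C^1$ and, from dimension five on, without the taming condition.

As applications, we show that rational ellipsoids of any dimension locally maximise suitable higher capacity ratios, and we obtain a systolic-diastolic inequality for strong symplectic magnetic fields in higher dimensions.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper compares the volume of an odd-symplectic form with the actions of its closed characteristics, when the characteristic flow is close to a periodic one. We first review what is known for contact forms and for Zoll odd-symplectic forms, and then state our results. Everywhere, $S^1=\R/\Z$ and $\Sigma$ is a closed connected oriented manifold of dimension $2n+1\geq3$. Periods of orbits need not be minimal.

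\subsection{The known inequalities}
\subsubsection*{Contact forms}
A contact form $\alpha_*$ on $\Sigma$ is called \emph{Besse} if its Reeb flow is periodic, say with minimal common period $T_*$, and \emph{Zoll} if the resulting circle action is free. For a nearby contact form $\alpha$, let $T_{\min}(\alpha)$ and $T_{\max}(\alpha)$ be the least and the greatest period of a closed Reeb orbit within a small fixed interval around $T_*$. The contact systolic-diastolic inequality reads
\begin{equation}\label{e:contact}
\Big(\frac{T_{\min}(\alpha)}{T_*}\Big)^{n+1}\leq\frac{\int_\Sigma\alpha\wedge(\di\alpha)^n}{\int_\Sigma\alpha_*\wedge(\di\alpha_*)^n}\leq\Big(\frac{T_{\max}(\alpha)}{T_*}\Big)^{n+1}.
\end{equation}
Its study was initiated by \'Alvarez Paiva and Balacheff \cite{APB14}. For Zoll forms, the systolic inequality was proved in the $C^3$-topology on $S^3$ \cite{ABHS18}, on all three-manifolds \cite{BK21}, and then in all dimensions \cite{AB23}. Abbondandolo, Benedetti and Edtmair gained one derivative and showed that one cannot gain another.

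\begin{thm}[\cite{ABE}]\label{t:abe}
If $\alpha_*$ is Zoll, then \eqref{e:contact} holds in a $C^2$-neighbourhood of $\alpha_*$.
\end{thm}

\begin{rmk}
For Besse forms on three-manifolds, the left inequality in \eqref{e:contact} was proved in the $C^3$-topology by Abbondandolo, Lange and Mazzucchelli \cite{ALM22}, using global surfaces of section. We know of no corresponding result in higher dimensions.
\end{rmk}

\subsubsection*{Odd-symplectic forms}
A closed two-form $\Omega$ on $\Sigma$ is \emph{odd-symplectic} if its kernel is everywhere one-dimensional. We call it \emph{Besse} if $\ker\Omega$ is spanned by the generator of an effective $S^1$-action. The \emph{order} of the action, and of the form, is the largest cardinality of a stabiliser. Besse forms of order one are called \emph{Zoll}.

Benedetti and Kang \cite{BK19} attached a polynomial $P$ to a Zoll form $\Omega_*$, and a volume and two extremal actions to each nearby cohomologous form; the definitions are recalled below. They conjectured that
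\begin{equation}\label{e:bk}
P(\Amin)\leq\Vol\leq P(\Amax)
\end{equation}
in a $C^{j}$-neighbourhood of $\Omega_*$ for some $j\geq1$, with equality exactly for Zoll forms \cite[Conjecture~1]{BK19}. They proved this with $j=2$ in dimension three and for bundles with vanishing real Euler class. Sanjay settled the remaining cases.

\begin{thm}[\cite{BK19,San25}]\label{t:bks}
If $\Omega_*$ is Zoll, then \eqref{e:bk} holds in a $C^2$-neighbourhood of $\Omega_*$ in its cohomology class, with equality exactly for Zoll forms.
\end{thm}

\subsection{Systolic geometry near a circle action}
Fix a nowhere vanishing vector field $V$ on $\Sigma$ whose flow $\phi_t$ is an effective $S^1$-action. A form is \textbf{basic} if it is invariant and annihilated by $\iota_V$. Choose a Riemannian metric, an invariant one-form $\eta$ with $\eta(V)=1$, and an invariant complex structure $J$ on $\ker\eta$ such that $V$ and $J$ induce the orientation of $\Sigma$. We assume that $J$ exists. This is so if $V$ positively spans the kernel of a Besse form, and then we take $J$ compatible with that form.

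\begin{dfn}
Let $K\geq1$. A two-form $\Omega$ is \textbf{$K$-tame} if
\[
|\Omega|\leq K,\qquad \Omega(\xi,J\xi)\geq K^{-1}|\xi|^2,\quad\forall\,\xi\in\ker\eta.
\]
\end{dfn}

Let $\Omega_0$ be a closed basic two-form, used as a reference, and write $\Omega_\alpha:=\Omega_0+\di\alpha$ for a one-form $\alpha$. Following \cite{BK19}, we define the \textbf{volume} and the \textbf{polynomial} $P$ by
\[
\Vol(\alpha):=\int_0^1\Big(\int_\Sigma\alpha\wedge\Omega_{r\alpha}^n\Big)\di r,\qquad
P(A):=\int_0^A\Big(\int_\Sigma\eta\wedge(\Omega_0+a\,\di\eta)^n\Big)\di a.
\]
Fix $\tau\in(0,1)$ such that $1$ is the only period of an orbit of $V$ in $[1-\tau,1+\tau]$. Suppose that $\ker\Omega_\alpha$ is spanned by a vector field $X$ close to $V$, with flow $\psi_t$. A \textbf{short orbit} is a loop $\gamma(t)=\psi_{tT}(z)$, $t\in S^1$, where $\psi_T(z)=z$ and $|T-1|\leq\tau$. It may be multiply covered. By compactness, such periods $T$ tend to $1$ as $X$ tends uniformly to $V$, so the choice of $\tau$ is immaterial. The \textbf{action} of $\gamma$ is
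\begin{equation}\label{e:action}
\mathcal A_\alpha(\gamma):=\int_{S^1}\gamma^*\alpha+\int_{[0,1]\times S^1}\Gamma^*\Omega_0,
\end{equation}
where $\Gamma$ is a thin cylinder from an orbit of $V$ to $\gamma$, see Section \ref{ss:action}. We write $\Amin$ and $\Amax$ for the infimum and the supremum of $\mathcal A_\alpha$ over the short orbits. Our main result is the following.

\begin{thm}\label{t:main}
For every $K\geq1$ there is $\delta>0$ with the following property. Let $\Omega_0$ be a closed basic two-form, let $\Omega=\Omega_0+\di\alpha$ be $K$-tame, and suppose that $\ker\Omega$ is spanned by a vector field $X$ with $\|X-V\|_{C^1}\leq\delta$. Then $\Amin$ and $\Amax$ are attained, and
\begin{equation}\label{e:main}
P(\Amin)+(\Amax-\Amin)^{n+1}\ \leq\ \Vol(\alpha)\ \leq\ P(\Amax)-(\Amax-\Amin)^{n+1}.
\end{equation}
Moreover, the following conditions are equivalent:
\begin{enumerate}[\upshape(a)]
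\item $\Vol(\alpha)=P(\Amin)$ or $\Vol(\alpha)=P(\Amax)$;
\item a diffeomorphism isotopic to the identity carries $X$ to $V$, up to a positive function;
\item $\Omega$ is Besse, and its order is at most that of $V$;
\item every point of $\Sigma$ lies on a short orbit.
\end{enumerate}
\end{thm}

No derivative of $\Omega$ is controlled here, $\Omega$ need not be close to a given Besse form, and $\delta$ does not depend on the cohomology class. Theorems \ref{t:bks} and \ref{t:abe} are special cases of the next two statements.

\begin{cor}\label{c:odd}
Every Besse odd-symplectic form has a $C^1$-neighbourhood in its cohomology class on which the conclusions of Theorem \ref{t:main} hold. In particular, \cite[Conjecture 1]{BK19} is true in the $C^1$-topology.
\end{cor}

\begin{cor}\label{c:contact}
Let $\alpha_*$ be a Besse contact form. Then \eqref{e:contact} holds whenever $\di\alpha$ is $C^0$-close to $\di\alpha_*$ and the Reeb vector field of $\alpha$ is $C^1$-close to that of $\alpha_*$; for instance, when $\alpha$ is $C^2$-close to $\alpha_*$. Either equality holds if and only if the Reeb orbits of $\alpha$ have a common period close to $T_*$.
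\end{cor}

Both hypotheses of Theorem \ref{t:main} are needed.

\begin{thm}\label{t:sharp}
Let $\Omega_*$ be a Besse form whose kernel is spanned by $V$, and take $\Omega_0=\Omega_*$.
\begin{enumerate}[\upshape(i)]
\item There is a sequence of odd-symplectic forms $\Omega_\alpha$ with $\Vol(\alpha)<P(\Amin)$ which is bounded in $C^1$ and converges to $\Omega_*$ in $C^{0,\theta}$ for every $\theta<1$.
\item If $\dim\Sigma\geq5$, there is a sequence of odd-symplectic forms $\Omega_\alpha$ with $\Vol(\alpha)<P(\Amin)$ whose kernels are spanned by vector fields converging to $V$ in $C^1$.
\end{enumerate}
\end{thm}

Part (i) is the odd-symplectic version of examples in \cite{ABHS18,ABE}. Part (ii) uses the finiteness of $\pi_1(\mathrm{SO}(2n))$ for $n\geq2$. We do not know whether tameness can be dropped in dimension three.

\begin{rmk}
The existence of short orbits in such perturbative situations is classical \cite{Bot80,Gin87,Ker99}. The plan of our proof, namely a normal form followed by an integration by parts in the volume, is that of Abbondandolo and Benedetti \cite{AB23}, which is also followed in \cite{San25}. Those papers use Bottkol's normal form and an exact formula for the volume. We obtain a normal form from an explicit average, in the spirit of the centre of mass construction in \cite{Wei74}, and this is insensitive to stabilisers. We then estimate the error in the volume pointwise \emph{before} integrating by parts, so that $\Omega$ is never differentiated.
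\end{rmk}

\subsubsection*{The example of rational ellipsoids}
For a convex body $D\subset\C^{n+1}$, let $c_k(D)$ denote either the $k$-th Ekeland--Hofer capacity or the $k$-th Gutt--Hutchings capacity.

\begin{thm}\label{t:ell}
Let $E=\{\sum_{j=0}^n\pi|z_j|^2/a_j\leq1\}$, let $b>0$ be such that all $b/a_j$ are integers, and put $k:=\sum_jb/a_j-n$. Every smooth domain $D$ sufficiently $C^2$-close to $E$ satisfies
\[
\frac{c_k(D)^{n+1}}{\vol(D)}\leq\frac{c_k(E)^{n+1}}{\vol(E)},
\]
and the inequality is strict unless $\partial D$ is Besse.
\end{thm}

Baracco, Bernardi, Lange and Mazzucchelli \cite{BBLM} proved this in $\C^2$ for the $C^3$-topology. They also showed that these are exactly the pairs $(E,k)$ for which $E$ is a local maximiser among ellipsoids. The case $k=1$ is contained in \cite{ABE}.

\subsubsection*{The example of strong magnetic fields}
Let $(N,\sigma)$ be a closed connected symplectic manifold with a metric conformal to a $\sigma$-compatible one. On low energy levels of the associated twisted cotangent bundle, the characteristics are almost tangent to the fibres of a circle bundle. This is the motivating example of \cite{BK19}, where it is observed that for $\dim N>2$ the odd-symplectic form is not close to the natural Zoll form. Systolic inequalities are known for surfaces \cite{BK22} and near Zoll magnetic systems of fixed strength \cite{San25}, but Zoll systems of arbitrarily low energy are very rigid \cite{BBS26}. Our estimates are uniform enough to cover the example.

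More generally, let $N$ be a closed connected symplectic submanifold of positive codimension in $(M^{2n+2},\omega)$, with symplectic normal bundle $\mathfrak q:\mathcal E\to N$. Let $H_*$ have a Morse--Bott minimum with value $0$ along $N$. Assume that its quadratic part on $\mathcal E$ is $fQ$, where $f:N\to(0,\infty)$ and $Q$ generates an effective $S^1$-action on each fibre. The kinetic energy above is of this kind. Let $P$ be the polynomial of $\Sigma:=\{Q=1\}$ with $\Omega_0:=\mathfrak q^*(\omega|_N)$.

\begin{thm}\label{t:mag}
There are $\eps_0>0$ and a $C^4$-neighbourhood $\mathcal N$ of $H_*$, among the functions which vanish along $N$ together with their differential, such that the following holds. For $H\in\mathcal N$ and $0<\eps<\eps_0$, let $D_\eps$ be the component of $\{H\leq\eps^2\}$ containing $N$. Then $\partial D_\eps$ carries periodic orbits $\gamma_\pm$ bounding small discs in $M$, whose symplectic areas $0<A_-\leq A_+$ satisfy
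\[
P(A_-)\leq\frac1{n+1}\int_{D_\eps}\omega^{n+1}\leq P(A_+).
\]
Both inequalities are strict unless $\omega|_{\partial D_\eps}$ is Besse.
\end{thm}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s:vol} introduces linear models and collects the properties of the volume and the action.
\item Section \ref{s:normal} contains the normal form. No two-form appears there.
\item In Section \ref{s:ineq}, we prove Theorem \ref{t:main} and its two corollaries.
\item The examples of Theorem \ref{t:sharp} are built in Section \ref{s:sharp}.
\item Section \ref{s:appl} is devoted to Theorems \ref{t:ell} and \ref{t:mag}.
\end{itemize}

\subsection*{Notations}
All forms and vector fields are smooth, and $r$ is a parameter in $[0,1]$. When $\Sigma$ lies in a Euclidean space, it carries the induced metric, with volume form $\vol$, and vector fields are viewed as vector-valued maps. For such a map $F$ we put $\|F\|_{C^1}:=\sup|F|+\sup|\di F|$.

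\section{The volume and the action}\label{s:vol}
\subsection{Linear models}
\begin{dfn}
A \textbf{$K$-bounded model} for $(V,\eta,J)$ consists of
\begin{itemize}
\item an embedding $\Sigma\subset\R^\nu$ such that $V(z)=Lz$, where $L$ is skew-symmetric and $e^L=\id$;
\item a smooth equivariant retraction $\Pi$ of the open $K^{-1}$-neighbourhood of $\Sigma$ onto $\Sigma$.
\end{itemize}
Setting $JV:=0$ and identifying $J_z$ with the matrix $J_z\circ\di_z\Pi$, we require that
\[
|L|,\quad |V|,\quad |V|^{-1},\quad|\di\Pi|,\quad|\di^2\Pi|,\quad|\eta|,\quad\|J\|_{C^1}
\]
are all at most $K$. Here $\di^2\Pi$ is the second derivative of $\Pi$.
\end{dfn}
A closed manifold with an action of a compact Lie group embeds equivariantly in an orthogonal representation \cite{Mos57}. With the nearest point projection as $\Pi$, this gives a $K$-bounded model for all large $K$. Note that $K\geq|L|\geq2\pi$.

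From here to the end of Section \ref{ss:reduced} we work in a $K$-bounded model and take $\tau=K^{-1}$; this is admissible by Lemma \ref{l:return} applied to $X=V$. \emph{The constants in $O(\cdot)$ and the smallness of $\delta$ depend only on $K$ and $\nu$.} In particular, they do not depend on $\Omega_0$ or on the diameter of $\Sigma$. Applying $\Pi$ to a segment, we see that every vector-valued map $F$ on $\Sigma$ satisfies
\begin{equation}\label{e:lip}
|F(z')-F(z)|\leq K\sup|\di F|\cdot|z'-z|,\qquad\text{if }|z'-z|<K^{-1}.
\end{equation}

\subsection{Variations and isotopies}\label{ss:action}
By \cite[Lemma 2.2]{BK19}, which holds for an arbitrary closed reference form, every path $\{\alpha_r\}$ of one-forms satisfies
\begin{equation}\label{e:var}
\frac{\di}{\di r}\Vol(\alpha_r)=\int_\Sigma\dot\alpha_r\wedge\Omega_{\alpha_r}^n.
\end{equation}
Hence adding an exact form does not change the volume. Moreover, $\Vol(A\eta)=P(A)$ for $A\in\R$. As $\di\eta$ is basic and basic forms of top degree vanish, \eqref{e:var} gives
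\begin{equation}\label{e:basic}
\Vol(A\eta+\zeta)=P(A)\qquad\text{for every basic one-form }\zeta.
\end{equation}
In particular, $P$ does not depend on $\eta$.

A \textbf{thin cylinder} for a loop $\gamma$ is a map $\Gamma:[0,1]\times S^1\to\Sigma$ such that $\Gamma(0,t)=\phi_t(z)$ for some $z$, $\Gamma(1,t)=\gamma(t)$, and $|\Gamma(r,t)-\gamma(t)|<K^{-1}$. Any loop uniformly close to an orbit $t\mapsto\phi_t(z)$ has one. Two thin cylinders $\Gamma,\Gamma'$ are joined by the homotopy $\Pi((1-s)\Gamma+s\Gamma')$. This homotopy fixes $\gamma$ and, by equivariance, moves the other end through orbits of $V$. Since $\di\Omega_0=0$ and $\iota_V\Omega_0=0$, Stokes' theorem shows that \eqref{e:action} does not depend on $\Gamma$.

The next lemma is the invariance property of \cite{BK19}, in the form we need.

\begin{lem}\label{l:iso}
Let $\{u_r\}$ be an isotopy from the identity to $u$, generated by $\{Y_r\}$, and put
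\[
\tilde\alpha:=u^*\alpha+\int_0^1u_r^*(\iota_{Y_r}\Omega_0)\,\di r.
\]
Then $\Omega_{\tilde\alpha}=u^*\Omega_\alpha$ and $\Vol(\tilde\alpha)=\Vol(\alpha)$. If $|u_r-\id|<(2K)^{-1}$ for all $r$, then the loop $\gamma(t)=u(\phi_t(z))$ has action $\mathcal A_\alpha(\gamma)=\int_0^1\tilde\alpha(V)(\phi_t(z))\,\di t$.
\end{lem}
\begin{proof}
Define $\alpha_r$ by the same formula for the isotopy up to time $r$. Cartan's formula gives $\Omega_{\alpha_r}=u_r^*\Omega_\alpha$ and $\dot\alpha_r=u_r^*\big(\iota_{Y_r}\Omega_\alpha+\di(\alpha(Y_r))\big)$. Since $\iota_{Y_r}\Omega_\alpha\wedge\Omega_\alpha^n$ is a multiple of $\iota_{Y_r}\Omega_\alpha^{n+1}=0$, the derivative \eqref{e:var} vanishes. For the action, use the thin cylinder $\Gamma(r,t)=u_r(\phi_t(z))$.
\end{proof}

\section{Vector fields close to a periodic one}\label{s:normal}
Let $X=V+R$ be a vector field on $\Sigma$ with $\|R\|_{C^1}\leq\delta$, where $\delta$ is small. Its flow satisfies
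\[
\psi_t(z)=e^{tL}z+\int_0^te^{(t-s)L}R(\psi_s(z))\,\di s.
\]
Differentiating in $z$ and using Gronwall's lemma, we get
\begin{equation}\label{e:flow}
\|\psi_t-\phi_t\|_{C^1}=O(\delta),\qquad\forall\,t\in[0,2].
\end{equation}

\subsection{The displacement after one turn}
\begin{lem}\label{l:return}
For every $z\in\Sigma$ there is a unique $T(z)\in[1-\tau,1+\tau]$ such that the vector $w(z):=\psi_{T(z)}(z)-z$ is orthogonal to $V(z)$. The maps $T$ and $w$ are smooth, and
\[
\|T-1\|_{C^1}+\|w\|_{C^1}=O(\delta),\qquad \di T(X)=O(\delta|w|),\qquad\di w(X)=Lw+O(\delta|w|),
\]
where the last two estimates are pointwise. The zeros of $w$ are the points on short orbits.
\end{lem}
\begin{proof}
Let $g(t,z):=\langle\psi_t(z)-z,Lz\rangle$. By \eqref{e:flow}, $g(1,z)=O(\delta)$. As $L$ is skew-symmetric and $\tau|L|\leq1$, for $|t-1|\leq\tau$ we have
\begin{equation}\label{e:gt}
\partial_tg=\langle X(\psi_t(z)),Lz\rangle=\langle e^{(t-1)L}Lz,Lz\rangle+O(\delta)\geq\cos(1)|Lz|^2+O(\delta)\geq\frac1{2K^2}.
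\end{equation}
So $T$ exists, is unique and smooth, and $T-1=O(\delta)$. Uniqueness gives the last assertion. At $t=T(z)$, both $\psi_t(z)-z$ and $\di_z\psi_t-\id$ are $O(\delta)$, and hence so is $\partial_zg$. Implicit differentiation yields $\di T=O(\delta)$, and then $\|w\|_{C^1}=O(\delta)$.

Differentiating $w(\psi_s(z))=\psi_{s+T(\psi_s(z))}(z)-\psi_s(z)$ at $s=0$ and applying \eqref{e:lip} to $R$, we find
\begin{equation}\label{e:dw}
\di w(X)=\big(1+\di T(X)\big)X(z+w)-X(z)=\di T(X)\,X(z+w)+Lw+O(\delta|w|).
\end{equation}
The derivative of the identity $\langle w,Lz\rangle=0$ along $X$ is therefore
\[
0=\di T(X)\langle X(z+w),Lz\rangle+\langle Lw,Lz\rangle+\langle w,L^2z\rangle+O(\delta|w|).
\]
The two middle terms cancel by skew-symmetry. Now \eqref{e:gt} gives $\di T(X)=O(\delta|w|)$, and \eqref{e:dw} gives the estimate for $\di w(X)$.
\end{proof}

\subsection{A normal form by averaging}
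\begin{prp}\label{p:normal}
There are an isotopy $\{u_r\}$ from the identity to a diffeomorphism $u$ and a smooth map $W:\Sigma\to\R^\nu$ with
\[
\|u_r-\id\|_{C^1}+\sup|\partial_ru_r|+\|W\|_{C^1}=O(\delta),
\]
such that the vector field $Z:=u^*(TX)-V$ satisfies the pointwise estimates
\begin{equation}\label{e:normal}
\phi_t^*Z=W+O(\delta|W|),\quad\forall\,t\in[0,1],\qquad\qquad\langle W,V\rangle=O(\delta|W|).
\end{equation}
The short orbits of $X$ are exactly the loops $t\mapsto u(\phi_t(z))$ with $W(z)=0$.
\end{prp}
\begin{proof}
Define
\[
m(z):=\int_0^1e^{-tL}\psi_{tT(z)}(z)\,\di t,\qquad v_r(z):=\Pi\big((1-r)z+r\,m(z)\big),\qquad v:=v_1.
\]
By \eqref{e:flow} and Lemma \ref{l:return}, $\|m-\id\|_{C^1}=O(\delta)$. Thus $\|v_r-\id\|_{C^1}$ and $\partial_rv_r$ are $O(\delta)$. Each $v_r$ is a local diffeomorphism of the closed connected manifold $\Sigma$ homotopic to the identity, hence a diffeomorphism. We put $u_r:=v_r^{-1}$ and $W:=w\circ u$. These maps satisfy the first estimate of the statement, and $\langle w,V\rangle=0$ implies $\langle W,V\rangle=O(\delta|W|)$.

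Differentiating $m$ along $X$, we obtain
\[
\di m(X)=\int_0^1\big(1+t\,\di T(X)\big)e^{-tL}X(\psi_{tT}(z))\,\di t.
\]
We multiply by $T$, use $\di T(X)=O(\delta|w|)$, and integrate by parts:
\[
\di m(TX)=\int_0^1e^{-tL}\,\partial_t\big(\psi_{tT}(z)\big)\di t+O(\delta|w|)=Lm+w+O(\delta|w|).
\]
Equivariance of $\Pi$ gives $\di_m\Pi(Lm)=V\circ v$. Since $z$ and $z+w$ lie on $\Sigma$, we also have
\[
w=\int_0^1\di_{z+rw}\Pi(w)\,\di r=\di_m\Pi(w)+O(\delta|w|).
\]
Therefore $\di v(TX)=V\circ v+w+O(\delta|w|)$, which means that $Z=W+O(\delta|W|)$.

By Lemma \ref{l:return}, $\di W(V+Z)=\di w(TX)\circ u=LW+O(\delta|W|)$. As $\di W(Z)=O(\delta|W|)$, it follows that $\di W(V)=LW+O(\delta|W|)$. So the curve $y(t):=e^{-tL}W(\phi_t(z))$ satisfies $\dot y=O(\delta|y|)$, and Gronwall's lemma gives $y(t)=W(z)+O(\delta|W(z)|)$ on $[0,1]$. Since $(\phi_t^*Z)(z)=e^{-tL}Z(\phi_t(z))=y(t)+O(\delta|y(t)|)$, this proves \eqref{e:normal}.

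Finally, $u(z)$ lies on a short orbit if and only if $W(z)=0$. In this case $W$ and $Z$ vanish along the $V$-orbit of $z$. Hence $t\mapsto u(\phi_t(z))$ is a trajectory of $TX$, on which $T$ is constant because $\di T(X)=O(\delta|w|)$. It is thus the short orbit starting at $u(z)$.
\end{proof}

\section{The local systolic-diastolic inequality}\label{s:ineq}
\subsection{The reduced action}\label{ss:reduced}
We keep the notation of Section \ref{s:normal}, and assume that $X$ spans the kernel of a $K$-tame form $\Omega=\Omega_\alpha$. Let $\tilde\alpha$ be the one-form which Lemma \ref{l:iso} associates with the isotopy of Proposition \ref{p:normal}. We set
\begin{gather*}
\tilde\Omega:=u^*\Omega,\qquad\tilde\Omega_t:=\phi_t^*\tilde\Omega,\qquad Z_t:=\phi_t^*Z,\\
\bar\alpha:=\int_0^1\phi_t^*\tilde\alpha\,\di t,\qquad\bar\Omega:=\Omega_{\bar\alpha}=\int_0^1\tilde\Omega_t\,\di t.
\end{gather*}
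The \textbf{reduced action} is the invariant function $S:=\bar\alpha(V)$. As $V+Z$ spans $\ker\tilde\Omega$, we have
\begin{equation}\label{e:kernel}
\iota_V\tilde\Omega_t=-\iota_{Z_t}\tilde\Omega_t=O(|W|).
\end{equation}

\begin{lem}\label{l:S}
The forms $\tilde\Omega_t$ and $\bar\Omega$ are $2K$-tame, and
\begin{equation}\label{e:dS}
\di S=O(|W|),\qquad\di S(JW)\geq\frac{|W|^2}{10K}.
\end{equation}
The actions of short orbits are the critical values of $S$. Thus, $\Amin=\min S$ and $\Amax=\max S$.
\end{lem}
\begin{proof}
For $\xi\in\ker\eta_z$, let $\xi':=-J_{u(z)}^2\di u(\xi)\in\ker\eta_{u(z)}$. We have $\di u=\id+O(\delta)$ and, by \eqref{e:lip}, $J_{u(z)}=J_z+O(\delta)$. Hence $\di u(\xi)=\xi'+O(\delta|\xi|)$ and $\di u(J\xi)=J\xi'+O(\delta|\xi|)$, so that
\[
\tilde\Omega(\xi,J\xi)=\Omega(\xi',J\xi')+O(\delta|\xi|^2).
\]
It follows that $\tilde\Omega$ is $2K$-tame. This condition is convex and invariant under $\phi_t$, so it holds for $\tilde\Omega_t$ and $\bar\Omega$ as well.

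Since $\bar\alpha$ is invariant and $\iota_V\Omega_0=0$, Cartan's formula and \eqref{e:kernel} give
\[
\di S=-\iota_V\bar\Omega=\int_0^1\iota_{Z_t}\tilde\Omega_t\,\di t=O(|W|).
\]
Now take $\xi:=Z-\eta(Z)V\in\ker\eta$, which is $O(|W|)$. By \eqref{e:normal},
\[
Z_t=\xi+\eta(Z)V+O(\delta|W|),\qquad JW=J\xi+O(\delta|W|),\qquad\langle\xi,W\rangle=(1+O(\delta))|W|^2.
\]
In particular, $|\xi|\geq|W|/2$. By \eqref{e:kernel}, $\iota_V\tilde\Omega_t=O(\delta)$. Therefore,
\[
\tilde\Omega_t(Z_t,JW)=\tilde\Omega_t(\xi,J\xi)+O(\delta|W|^2)\geq\Big(\frac1{8K}+O(\delta)\Big)|W|^2,
\]
and integration in $t$ proves \eqref{e:dS}. So the critical points of $S$ are the zeros of $W$. The short orbit corresponding to such a zero $z$ has action $S(z)$ by Lemma \ref{l:iso}.
\end{proof}

\begin{prp}\label{p:vol}
For every $A\in\R$, we have
\[
\Vol(\alpha)-P(A)=\int_\Sigma(S-A)\,\mu_A+O\Big(\delta\int_\Sigma|S-A|\,\vol\Big),
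\]
where $\mu_A:=\int_0^1\eta\wedge\big(\bar\Omega+r(A-S)\di\eta\big)^n\di r$.
\end{prp}
\begin{proof}
We argue in three steps.
\medskip

\noindent\underline{Step 1}. \textit{We have $\Vol(\bar\alpha)-P(A)=\int_\Sigma(S-A)\mu_A$.}
\smallskip

The form $\zeta:=\bar\alpha-S\eta$ is basic. The path $\bar\alpha+r(A-S)\eta$ joins $\bar\alpha$ to $A\eta+\zeta$, which has volume $P(A)$ by \eqref{e:basic}. Apply \eqref{e:var} to this path, noting that the term $\di S\wedge\eta$ disappears after multiplication by $\eta$.
\medskip

\noindent\underline{Step 2}. \textit{We have $\Vol(\alpha)-\Vol(\bar\alpha)=O\big(\int_\Sigma|W|^2\,\vol\big)$.}
\smallskip

Integration by parts in $t$ and Cartan's formula show that, for some function $F$,
\[
\tilde\alpha-\bar\alpha=\int_0^1t\,\partial_t(\phi_t^*\tilde\alpha)\,\di t=\beta+\di F,\qquad\beta:=\int_0^1t\,\iota_V\tilde\Omega_t\,\di t.
\]
Put $\Theta_r:=\bar\Omega+r\,\di\beta=(1-r)\bar\Omega+r\tilde\Omega$. By Lemma \ref{l:iso} and \eqref{e:var},
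\[
\Vol(\alpha)-\Vol(\bar\alpha)=\int_0^1\Big(\int_\Sigma\beta\wedge\Theta_r^n\Big)\di r.
\]
As the integrand has top degree and $\beta(V)=0$, we can write
\[
\beta\wedge\Theta_r^n=\eta\wedge\iota_V(\beta\wedge\Theta_r^n)=-n\,\eta\wedge\beta\wedge\iota_V\Theta_r\wedge\Theta_r^{n-1}.
\]
Here $|\Theta_r|\leq2K$, while both $\beta$ and $\iota_V\Theta_r$ are $O(|W|)$ by \eqref{e:kernel}.
\medskip

\noindent\underline{Step 3}. \textit{We have $\int_\Sigma|W|^2\,\vol=O\big(\delta\int_\Sigma|S-A|\,\vol\big)$.}
\smallskip

The vector field $JW$ is tangent to $\Sigma$ and $\|JW\|_{C^1}=O(\delta)$, so its divergence is $O(\delta)$. By \eqref{e:dS} and the divergence theorem,
\[
\frac1{10K}\int_\Sigma|W|^2\,\vol\leq\int_\Sigma\di S(JW)\,\vol=-\int_\Sigma(S-A)\operatorname{div}(JW)\,\vol.\qedhere
\]
\end{proof}

\begin{cor}\label{c:criterion}
For every $K'\geq1$ there are $c,\delta_0>0$, depending only on $K$, $K'$ and $\nu$, with the following property. If $\delta\leq\delta_0$ and $\bar\Omega+(a-S)\di\eta$ is $K'$-tame for all $a\in[\min S,\max S]$, then
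\[
\Vol(\alpha)-P(\Amin)\geq c\int_\Sigma(S-\min S)\,\vol,\qquad P(\Amax)-\Vol(\alpha)\geq c\int_\Sigma(\max S-S)\,\vol.
\]
\end{cor}
\begin{proof}
On $\ker\eta$, a $K'$-tame form $\Theta$ induces the orientation of $J$ and satisfies $|\iota_\xi\Theta|\geq|\xi|/(KK')$. So its Pfaffian is bounded below, and $\eta\wedge\Theta^n\geq2c\,\vol$ for some $c>0$. At a point $z$, we have $r(A-S(z))=a-S(z)$ with $a=(1-r)S(z)+rA$. Hence $\mu_A\geq2c\,\vol$ for $A=\min S$ and for $A=\max S$. For these values $S-A$ does not change sign, and the error term in Proposition \ref{p:vol} is absorbed when $\delta$ is small.
\end{proof}

\subsection{Proofs of the main results}
\subsubsection*{Proof of Theorem \ref{t:main}}
We fix a linear model. Passing to the induced metric changes the norms by bounded factors. After enlarging $K$, the model is $K$-bounded and $\Omega$ is $K$-tame. Constants may now depend on the model and on $\di\eta$.

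By Lemma \ref{l:S}, $\Amin$ and $\Amax$ are attained. Put $\Delta:=\max S-\min S=\Amax-\Amin$, and let $\mathcal O$ be an orbit of $V$ on which $S$ is maximal. As $W$ vanishes on $\mathcal O$, we have $\di S=O(|W|)=O(\delta\,\dist(\cdot,\mathcal O))$, where $\dist$ is the Riemannian distance. Thus, for some constant $C$,
\begin{equation}\label{e:quad}
\max S-S\leq C\delta\,\dist(\cdot,\mathcal O)^2.
\end{equation}
In particular, $\Delta\leq C\delta\,(\operatorname{diam}\Sigma)^2$. Hence Corollary \ref{c:criterion} applies with $K'=4K$ for small $\delta$.

If $\Delta=0$, that corollary already gives \eqref{e:main}. Otherwise, \eqref{e:quad} shows that $S-\min S\geq\Delta/2$ on the neighbourhood of $\mathcal O$ of radius $\varrho:=\sqrt{\Delta/(2C\delta)}\leq\operatorname{diam}\Sigma$. The diameters of the orbits of $V$ have a positive lower bound $d_0$. So this neighbourhood contains at least $d_0/(2\varrho)$ disjoint balls of radius $\varrho$, and its volume is at least a constant times $\varrho^{2n}$. We deduce that
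\[
\Vol(\alpha)-P(\Amin)\geq c'\delta^{-n}\Delta^{n+1}
\]
for a constant $c'>0$. When $\delta^n\leq c'$, this gives the left inequality in \eqref{e:main}. The right one follows by exchanging maximum and minimum.

We turn to the equivalences. If (a) holds, then $\Delta=0$ by \eqref{e:main}. So $W=0$ by \eqref{e:dS} and $u^*(TX)=V$, which is (b). Clearly, (b) implies (c). If (d) holds, then $W=0$, $S$ is constant, and \eqref{e:main} gives (a).

It remains to show that (c) implies (d) for small $\delta$. Let $k$ be the order of $V$, and write $o(1)$ for quantities tending to zero with $\delta$. The periods of the orbits of $V$ are positive multiples of $1/k!$. By compactness, and since $V$ has no zeros, each period of $X$ in $(0,2k+1]$ is $o(1)$-close to one of them.

Assume (c). Let $\ell(z)$ be the minimal $X$-period of $z$, multiplied by the cardinality of the stabiliser of $z$ under the action associated with $\Omega$. This is the $X$-time taken by one full turn of that action, so $\ell$ is smooth. Moreover, $\chi_s(z):=\psi_{s\ell(z)}(z)$ is an $S^1$-action with the same stabilisers, hence effective. A short orbit exists, and on it $\ell\leq2k$. As $\Sigma$ is connected, the previous paragraph shows that $\ell=t_0+o(1)$ on all of $\Sigma$, where $t_0$ is one of the finitely many periods of $V$ in $(0,2k]$. Then $\phi_{t_0}$ is $o(1)$-close to $\chi_1=\id$. For small $\delta$ this forces $\phi_{t_0}=\id$, so $t_0$ is an integer.

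The diffeomorphism $\chi_{1/t_0}$ has order exactly $t_0$, and all its powers are $o(1)$-close to the identity. By Newman's theorem \cite{New31}, homeomorphisms of a given finite order greater than one on a closed connected manifold cannot have all their orbits arbitrarily small. Thus $t_0=1$, and (d) holds.\qed

\subsubsection*{Proof of Corollary \ref{c:odd}}
A Besse form $\Omega_*$ tames a compatible $J$, so all forms $C^0$-close to it are $K$-tame for a fixed $K$. The generator $X$ of $\ker\Omega$ with $\eta(X)=1$ is a smooth pointwise function of $\Omega$. Hence it is $C^1$-close to $V$ if $\Omega$ is $C^1$-close to $\Omega_*$, and Theorem \ref{t:main} applies.

Let $\Omega_*$ be Zoll. The theorem holds for every $\alpha$ with $\Omega=\Omega_\alpha$, including the normalised one-forms used in \cite{BK19}, and for these our volume, action and polynomial are the ones defined there. The closed characteristics considered in \cite{BK19} stay close to a fibre, by Proposition 7.4(i) of that paper, and wind once around it. They are therefore our short orbits. Finally, (c) says that $\Omega$ is Zoll.\qed

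\subsubsection*{Proof of Corollary \ref{c:contact}}
Let $V$ and $X$ be $T_*$ times the Reeb vector fields of $\alpha_*$ and $\alpha$, and take $\eta=\alpha_*/T_*$, $\Omega_0=0$. The action of a short orbit is its Reeb period, and
\[
(n+1)\Vol(\alpha)=\int_\Sigma\alpha\wedge(\di\alpha)^n,\qquad(n+1)P(A)=\Big(\frac A{T_*}\Big)^{n+1}\int_\Sigma\alpha_*\wedge(\di\alpha_*)^n.
\]
So \eqref{e:main} implies \eqref{e:contact}. The equality case is the equivalence of (a) and (d), since (a) forces $\Amin=\Amax$.\qed

\section{Two counterexamples}\label{s:sharp}
In this section we prove Theorem \ref{t:sharp}.

\subsection{Removing volume along long orbits}
An effective circle action on a connected manifold has a free orbit. By the slice theorem and Darboux's theorem, this orbit has a neighbourhood $B_R\times S^1\subset\C^n\times S^1$, with coordinates $(z,t)$, on which $V=\partial_t$ and $\Omega_*$ is the standard form $\omega_{\mathrm{st}}$. Let $H$ be compactly supported there, and put $\alpha=H\di t$. Then $\Omega_\alpha$ is odd-symplectic, its kernel is spanned by $X=V+X_H$ with $\iota_{X_H}\omega_{\mathrm{st}}=\di_zH$, and $\Vol(\alpha)=\int H\,\di t\wedge\omega_{\mathrm{st}}^n$.

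Fix a compactly supported function $F(z)=f(|z|^2)\geq0$ on $B_R$ with $-\pi\leq f'\leq0$, and $f'=-\pi$ on $[0,R^2/4]$. Let $k\geq2$ be an integer. In unit time, the flow of $F/k$ multiplies each point by $e^{i\vartheta}$ with $\vartheta\in[0,2\pi/k]$, and $\vartheta=2\pi/k$ on $B_{R/2}$. So its one-periodic orbits are constant. Take $z_0$ with $|z_0|=R/4$ and a ball $B\subset B_{R/4}$ about the origin, so small that
\[
\jmath:B\times\R/k\Z\to B_R\times S^1,\qquad\jmath(y,s):=\big(e^{2\pi is/k}(z_0+y),\ s\bmod1\big)
\]
is an embedding. Call its image $\mathcal T$. The map $\jmath$ pulls back $\omega_{\mathrm{st}}+\di(F/k)\wedge\di t$ to $\omega_{\mathrm{st}}$.

Let $G$ be a compactly supported radial function on $B$, constant near the origin, which we view as a function on $\mathcal T$. Put $H:=F/k+G$, and choose $G$ so negative that $\Vol(\alpha)<0$. In the coordinates $(y,s)$,
\begin{equation}\label{e:twist}
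X=\partial_s+g(|y|)\,iy,
\end{equation}
where $g(|y|)$ vanishes near $0$ and near $\partial B$. The set $\mathcal T$ is invariant, and all periods in it are multiples of $k$. Hence the short orbits are orbits of $V$ outside $\mathcal T$. Their actions are non-negative, and zero outside the support of $H$. Thus,
\begin{equation}\label{e:viol}
\Vol(\alpha)<0=P(0)=P(\Amin).
\end{equation}

\subsubsection*{Proof of Theorem \ref{t:sharp}(i)}
Take $k=2$ and $H_\lambda(z,t):=\lambda^2H(z/\lambda,t)$ for $\lambda\in(0,1]$. This rescaling conjugates the flows in the tube, and multiplies the actions by $\lambda^2$ and the volume by $\lambda^{2n+2}$. So \eqref{e:viol} persists. The forms $\di_zH_\lambda\wedge\di t$ are bounded in $C^1$ and tend to zero in $C^0$ as $\lambda\to0$. By interpolation, they tend to zero in $C^{0,\theta}$ for all $\theta<1$.\qed

\begin{rmk}
Apply the same rescaling to a $C^2$-small autonomous bump function $H\geq0$. Then $\Amax-\Amin$ is proportional to $\lambda^2$, and $\Vol(\alpha)-P(\Amin)$ to $\lambda^{2n+2}$. So the exponent $n+1$ in \eqref{e:main} cannot be lowered.
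\end{rmk}

\subsection{Untwisting in dimension at least five}
\subsubsection*{Proof of Theorem \ref{t:sharp}(ii)}
We let $k\to\infty$, and remove the fast rotation in \eqref{e:twist} by two diffeomorphisms supported in $\mathcal T$. As $n\geq2$, we have $\pi_1(\mathrm{SO}(2n))=\Z/2\Z$, so the loop $\vartheta\mapsto e^{i\vartheta}\,\id$, $\vartheta\in\R/4\pi\Z$, is contractible in $\mathrm{SO}(2n)$. Fix a smooth map $c:[0,1]\times\R/4\pi\Z\to\mathrm{SO}(2n)$, independent of $k$, such that
\[
c(\sigma,0)=\id,\qquad c(\sigma,\vartheta)=\id\ \text{ for $\sigma$ near }0,\qquad c(\sigma,\vartheta)=e^{i\vartheta}\ \text{ for $\sigma$ near }1.
\]
Abbreviating $g=g(|y|)$, define
\[
\Phi_r(y,s):=\big(c(s/k,rkg)\,e^{-irsg}\,y,\ s\big),\qquad s\in[0,k].
\]
The first component equals $e^{-irsg}y$ near $s=0$ and $e^{-ir(s-k)g}y$ near $s=k$, and it is a rotation on each sphere about the origin. So $\{\Phi_r\}$ is a compactly supported isotopy of $B\times\R/k\Z$ with $\Phi_0=\id$. The map $\Phi_1$ sends the trajectory $e^{isg}y$ of \eqref{e:twist} to $c(s/k,kg)y$. Therefore,
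\[
(\Phi_1)_*X=\partial_s+\tfrac1k\,\mathsf M\big(s/k,kg(|y|)\big)y,\qquad\mathsf M:=(\partial_\sigma c)\,c^{-1}.
\]
The map $\mathsf M$ has compact domain, so it is bounded together with its derivatives.

Next, we apply a diffeomorphism of $B$ of the form $y\mapsto\kappa(|y|)\,y/|y|$. It commutes with rotations, so it only replaces $g$ by $\tilde g:=g\circ\kappa^{-1}$ in the last formula. In the variable $\log|y|$, the support of $g$ is a compact subset of a half-line. A compactly supported diffeomorphism of this half-line can stretch the support by any factor. We can thus arrange that $|\rho\,\tilde g'(\rho)|\leq1/k$ for all $\rho$, with $\kappa$ isotopic to the identity with compact support. Then the vector field $\frac1k\mathsf M(s/k,k\tilde g(|y|))y$ has $C^1$-norm $O(1/k)$.

The first two derivatives of $\jmath$ and of its inverse are bounded independently of $k$, and $\|X_{F/k}\|_{C^1}=O(1/k)$. We have therefore found a diffeomorphism $u$ of $\Sigma$, isotopic to the identity with support in $\mathcal T$, such that $\|u^*X-V\|_{C^1}=O(1/k)$. By Lemma \ref{l:iso}, $u^*\Omega_\alpha=\Omega_{\tilde\alpha}$, where $\Vol(\tilde\alpha)=\Vol(\alpha)$ and $\tilde\alpha=\alpha$ outside $\mathcal T$. The short orbits and their actions are unchanged, so $\tilde\alpha$ satisfies \eqref{e:viol}.\qed

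\section{Ellipsoids and magnetic fields}\label{s:appl}
\subsection{Higher capacity ratios}
Let $D$ be a smooth strongly convex body around the origin, $H_D$ the two-homogeneous function equal to $1$ on $\partial D$, and $H_D^*$ its Legendre transform. On the space of $W^{1,2}$-loops $x:S^1\to\C^{n+1}$ with zero mean, where $S^1$ acts by time shift, set
\[
\mathcal H_D(x):=\int_{S^1}H_D^*(-i\dot x)\,\di t,\qquad\mathcal B(x):=\frac12\int_{S^1}\langle-i\dot x,x\rangle\,\di t.
\]
The spectral invariant $s_k(D)$ of \cite{EH87} is the infimum of the numbers $a$ for which the set $\{\mathcal B=1,\ \mathcal H_D<a\}$ has rational Fadell--Rabinowitz index at least $k$. This index does not decrease under equivariant maps, and it equals $k$ on the unit sphere of a unitary representation on $\C^k$ without non-zero fixed vectors \cite{FR78}.

We have $c_k(D)\leq s_k(D)$. For Ekeland--Hofer capacities this is \cite[Proposition 3.1]{BBLM}, and for Gutt--Hutchings capacities equality holds \cite{Mat24}. On an ellipsoid, $c_k$ is the $k$-th term in the ordered list, with repetitions, of the positive multiples of the $a_j$. So $c_k(E)=b$ in Theorem \ref{t:ell}.

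\subsubsection*{Proof of Theorem \ref{t:ell}}
Pulled back radially to $\partial E$, the standard contact form of $\partial D$ is $C^2$-close to that of $\partial E$. The latter is Besse, and $b$ is a multiple of its minimal common period. Iterating the orbit of period $T_{\min}$ in Corollary \ref{c:contact}, we find a closed Reeb orbit $\gamma$ on $\partial D$ with a period $T$ close to $b$ such that
\[
T^{n+1}/\vol(D)\leq b^{n+1}/\vol(E),
\]
with strict inequality unless $\partial D$ is Besse. It suffices to show that $s_k(D)\leq T$. Estimates of this kind are proved in \cite[Section 2]{BBLM}; we include a direct argument.

Put $\mathcal G:=\mathcal H_D-T\mathcal B$, and let $x$ be the loop $t\mapsto\gamma(Tt)$ minus its mean. From $\dot\gamma=i\nabla H_D(\gamma)$ we get $\nabla H_D^*(-i\dot x(t))=T\gamma(Tt)$, so $x$ is a critical point of $\mathcal G$. By homogeneity and invariance, $\mathcal G$ and its differential vanish at all loops $x'=\rho\,x(\cdot+\vartheta)$ with $\rho\geq0$.

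Let $\mathbb F$ be the complex span of the loops $e^{2\pi ilt}\mathbf e_j$ with $l\geq1$ and $la_j<b$, where $(\mathbf e_j)$ is the standard basis. It has dimension $k-1$, and $\mathcal H_E\leq(b-\min_ja_j)\mathcal B$ on it. Given $\eps>0$, for $D$ close to $E$ the Hessian of $H_D^*$ away from the origin is at most $1+\eps$ times that of the quadratic form $H_E^*$. With $\eps$ small, Taylor's formula yields
\[
\mathcal G(x'+y)\leq(1+\eps)\mathcal H_E(y)-T\mathcal B(y)<0,\qquad\forall\,y\in\mathbb F\setminus\{0\}.
\]
Hence the equivariant map $(\rho e^{2\pi i\vartheta},y)\mapsto\rho\,x(\cdot+\vartheta)+y$ sends the unit sphere of $\C\oplus\mathbb F$ to non-zero loops with $\mathcal G\leq0$. On such loops $\mathcal B>0$. After rescaling, we get an equivariant map from this sphere to $\{\mathcal B=1,\ \mathcal H_D\leq T\}$, and so $s_k(D)\leq T$.\qed

\subsection{Low energy levels near a symplectic minimum}
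\subsubsection*{Proof of Theorem \ref{t:mag}}
We stretch the base by the factor $1/\eps$, and use that the constants in Corollary \ref{c:criterion} do not depend on the diameter of $\Sigma$.
\medskip

\noindent\underline{Step 1}. \textit{The form on the energy level.}
\smallskip

The weights $k_j\geq1$ of the action split $\mathcal E$ into Hermitian bundles $\mathcal E_j$, with $Q=\pi\sum k_j|y_j|^2$. Embedding each of them in a trivial Hermitian bundle, we get $\mathcal E\subset N\times\C^l$, with a linear action on $\C^l$. Let $\lambda:=\frac12\langle iy,\di y\rangle$, and write $\sigma$ for $\omega|_N$ and its pull-backs. By the symplectic neighbourhood theorem, we may identify a neighbourhood of $N$ with one of the zero section in $(\mathcal E,\sigma+\di\lambda)$; compare \cite[Section 1.2]{BBS26}. The form $\eta:=\lambda|_\Sigma$ is invariant and $\eta(V)=1$.

For $(q,y)\in\Sigma$, Taylor's formula gives $H(q,sy)=s^2\widehat H(q,y,s)$, where $\widehat H$ depends continuously in $C^2$ on $H\in C^4$, and $\widehat H_*(q,y,0)=f(q)$. Solving $h\,\widehat H(q,y,\eps\sqrt h)=1$, we see that $\partial D_\eps$ is the image of $(q,y)\mapsto(q,\eps\sqrt h\,y)$ for a function $h$ on $\Sigma$. Put $h_0:=1/(f\circ\mathfrak q)$. The number
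\[
\delta_1:=\eps+\|h-h_0\|_{C^2}
\]
is as small as we wish if $\eps_0$ and $\mathcal N$ are small. The form $\eps^{-2}\omega$ pulls back to
\[
\Omega=\eps^{-2}\sigma+\di(h\eta).
\]
We take $\eps^{-2}\sigma$ as reference form and $\alpha=h\eta$. Below, constants are independent of $\eps$ and $H$.
\medskip

\noindent\underline{Step 2}. \textit{A family of uniformly bounded models.}
\smallskip

The form $\di\eta$ is non-degenerate on $\mathcal V:=\ker\eta\cap\ker\di\mathfrak q$. Let $\mathcal W$ be the $\di\eta$-orthogonal complement of $\mathcal V$ in $\ker\eta$; it projects isomorphically onto the tangent spaces of $N$. Let $J$ be invariant and $\di\eta$-compatible on $\mathcal V$, and the lift of a $\sigma$-compatible structure on $\mathcal W$.

Embed $N$ in some $\R^d$, with nearest point projection $\Pi_N$. Then $\Sigma\subset\R^d\times\C^l$ has the equivariant retraction
\[
\Pi(x,y):=\big(q,\ p_qy/\sqrt{Q(p_qy)}\big),\qquad q=\Pi_N(x),
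\]
where $p_q$ is the orthogonal projection onto $\mathcal E_q$. We transport this model by $(x,y)\mapsto(x/\eps,y)$. This map does not decrease lengths, and it leaves $L$ and $|V|$ unchanged. The first component of the new retraction is $\Pi_N(\eps x)/\eps$, so the first two derivatives of the retraction remain bounded. The matrix $J\circ\di\Pi$ preserves $0\times\C^l$, so it is block triangular, and its off-diagonal block gets multiplied by $\eps$. The new models are therefore $K$-bounded for some $K$ independent of $\eps\in(0,1]$.
\medskip

\noindent\underline{Step 3}. \textit{The hypotheses of Corollary \ref{c:criterion}.}
\smallskip

The kernel of $\Omega$ is spanned by $X=V+X_{\mathcal V}+X_{\mathcal W}$, where $X_{\mathcal V}\in\mathcal V$ and $X_{\mathcal W}\in\mathcal W$ solve
\[
h\,\iota_{X_{\mathcal V}}\di\eta=\di(h-h_0)\ \text{ on }\mathcal V,\qquad\iota_{X_{\mathcal W}}(\sigma+\eps^2h\,\di\eta)=\eps^2\di h\ \text{ on }\mathcal W.
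\]
Before stretching, $\|X_{\mathcal V}\|_{C^1}=O(\delta_1)$ and $\|X_{\mathcal W}\|_{C^1}=O(\eps^2)$. As $X_{\mathcal V}$ has no component in $\R^d$, after stretching we have $\|X-V\|_{C^1}=O(\delta_1)$.

From now on, norms refer to the stretched model. Put $\Xi_a:=\eps^{-2}\sigma+a\,\di\eta$. The bundles $\mathcal V$ and $\mathcal W$ are $\Xi_a$-orthogonal. Stretching preserves lengths in $\mathcal V$, and multiplies those in $\mathcal W$ by a factor comparable to $1/\eps$. Hence, for small $\eps$ and for $a$ in a compact subset of $(0,\infty)$, the forms $\Xi_a$ are tame with a uniform constant. Since $\di h_0=O(\eps)$, we have $\Omega=\Xi_{h_0}+O(\delta_1)$. So $\Omega$ is $K$-tame after enlarging $K$.

The objects $h_0$, $\eta$, $\di\eta$ and $\eps^{-2}\sigma$ are invariant, and they extend to a uniform neighbourhood of $\Sigma$ with uniformly bounded and uniformly Lipschitz coefficients. Thus pulling back by $u$ changes each of them by $O(\delta_1)$. The integral in the definition of $\tilde\alpha$ is also $O(\delta_1)$, because $\partial_ru_r=O(\delta_1)$. It follows that
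\[
S=h_0+O(\delta_1),\qquad\bar\Omega+(a-S)\di\eta=\Xi_a+O(\delta_1).
\]
Therefore $S>0$, and Corollary \ref{c:criterion} applies for small $\delta_1$. It gives $P(\Amin)\leq\Vol(\alpha)\leq P(\Amax)$ for the reference form $\eps^{-2}\sigma$. If either is an equality, then $S$ is constant, $W=0$, and $\Omega$ is Besse.
\medskip

\noindent\underline{Step 4}. \textit{Conclusion.}
\smallskip

We multiply the reference form and $\alpha$ by $\eps^2$. This multiplies the actions by $\eps^2$ and all three terms of the inequality by $\eps^{2n+2}$. The map $(r,q,y)\mapsto(q,\eps\sqrt{rh}\,y)$ is a diffeomorphism from $(0,1]\times\Sigma$ to $D_\eps\setminus N$, and it pulls back $\omega$ to $\sigma+\di(r\eps^2h\eta)$. Hence
\[
\int_{D_\eps}\omega^{n+1}=(n+1)\Vol(\eps^2h\eta).
\]
A thin cylinder for a short orbit $\gamma$ projects to a disc in $N$ of diameter $O(\eps)$. The action of $\gamma$ is the $\sigma$-area of this disc plus the integral of $\lambda$ over the corresponding orbit in $\partial D_\eps$. By Stokes' theorem, this is the $\omega$-area of a small disc bounded by that orbit. We take for $\gamma_-$ and $\gamma_+$ short orbits of least and greatest action.\qed

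\end{document}
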